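\documentclass[12pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\FZ}{\mathsf{FZ}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\p}{\mathbf{p}}

\begin{document}

\title[Relations in the Gorenstein quotient]{Relations in the Gorenstein quotient of $R^*(\M_g)$ via polynomial moments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Faber-Zagier relations do not span the kernel of the $\lambda_g\lambda_{g-1}$ pairing on kappa polynomials. We enlarge them to an explicit inhomogeneous family, built from the same generating series, and prove that its homogeneous linear combinations are exactly this kernel, in every genus and degree. In particular, every tautological relation on $\M_g$ is such a combination. The proof classifies the polynomial invariants of the Hopf flows on an interval.
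\end{abstract}

\maketitle

\section{Introduction}

For $g\geq 2$, the tautological ring $R^*(\M_g)$ is the image of the graded ring $\Lambda=\Q[\kappa_1,\kappa_2,\ldots]$ in the rational Chow ring of $\M_g$. The class $\lambda_g\lambda_{g-1}$ vanishes on the boundary of $\Mb_g$, so the pairing
\begin{equation}\label{pairing}
\Lambda_d\times\Lambda_{g-2-d}\rightarrow\Q,\qquad (P,P')\mapsto\int_{\Mb_g}PP'\lambda_g\lambda_{g-1}
\end{equation}
factors through $R^*(\M_g)$. Dividing by its kernel gives the {\it Gorenstein quotient}, which Faber \cite{Faber} conjectured to be $R^*(\M_g)$ itself.

Faber and Zagier found their relations by studying the Gorenstein quotient. The relations were verified in that quotient in 2002 and were later proved in $R^*(\M_g)$ by Pandharipande and Pixton; see \cite{PP}. They span the kernel of (\ref{pairing}) for $g\leq 23$. For $g=24$ and $d=12$, however, the kernel has dimension $41$ and they span only $40$ dimensions. The remaining elements of the kernel are known as the missing relations. Janda and Pixton \cite{JP} related their number to the kappa rings of curves of compact type. Pixton \cite{Pixton} recently showed that the missing relation in genus $25$ is nonzero in $R^*(\M_{25})$, so Faber's conjecture is false. To my knowledge, no construction has been found that produces the missing relations.

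Many known relations say that an expression with an apparent pole has a limit. Clader's relations \cite{Clader} arise in this way from the equivariant theory of $[\mathbb{C}/\mathbb{Z}_r]$, and the relations of Pandharipande-Pixton-Zvonkine \cite{PPZ} arise from the $3$-spin theory. Janda \cite{Janda} showed that the discriminant of a generically semisimple Frobenius manifold yields nothing beyond the $3$-spin relations. Here we obtain all of the missing relations from a limit of a different kind, in which a level of the potential varies along with the potential.

Recall the series of Faber and Zagier. Let $p_1,p_3,p_4,p_6,\ldots$ be variables indexed by the positive integers not congruent to $2$ modulo $3$, and set
\[
A(t)=\sum_{i\geq0}\frac{(6i)!}{(3i)!(2i)!}t^i,\qquad B(t)=\sum_{i\geq0}\frac{(6i)!}{(3i)!(2i)!}\frac{6i+1}{6i-1}t^i,
\]
\[
\Psi(t,\p)=(1+p_3t+p_6t^2+\cdots)A(t)+(p_1+p_4t+p_7t^2+\cdots)B(t).
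\]
With $\kappa_0=2g-2$, define $\FZ_j(\sigma)\in\Lambda_j$ by
\[
\exp\Big(-\sum_{j\geq0}\kappa_j\,t^j\,[t^j]\log\Psi\Big)=\sum_{j,\sigma}\FZ_j(\sigma)\,t^j\p^\sigma,
\]
where $\sigma$ runs over partitions with no part congruent to $2$ modulo $3$. The Faber-Zagier relations of degree $d$ are the $\FZ_d(\sigma)$ for which $g-1+|\sigma|-3d$ is negative and even.

Our main result is as follows.

\begin{theorem}\label{main}
Fix $g\geq2$ and $0\leq d\leq g-2$, and put $k=g-2-d$. Let
\[
T(v)=\frac1{432}\left(1-\frac{1-3v}{(1+v)^{3/2}}\right)=\frac{v}{96}+\cdots,
\]
\[
\E_n(\sigma)=[v^{n-d-1}]\;(1+v)^{\frac{g-4-3d+|\sigma|}{2}}\sum_{j\geq0}\FZ_j(\sigma)\,T(v)^{j-d-1}\;\in\Lambda_{\leq n},
\]
and let $U\subset\Lambda$ be the linear span of the $\E_n(\sigma)$ with $2n>k+|\sigma|$. Then the kernel of the pairing (\ref{pairing}) in $\Lambda_d$ equals $U\cap\Lambda_d$, and the codimension of $U$ in $\Lambda$ is the number of partitions of $k$.

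In particular, every kappa polynomial of degree $d$ that vanishes in $R^d(\M_g)$ is a linear combination of these $\E_n(\sigma)$.
\end{theorem}

The Faber-Zagier relations are combinations of the $\E_n(\sigma)$ with $n\leq d$; see Remark \ref{FZinside}. The top-degree parts of the $\E_n(\sigma)$ span the same space as the Faber-Zagier relations of degree $n$ in genera $n+k$ and $n+k+1$. Thus the missing relations in genus $g$ come from linear dependencies among Faber-Zagier relations in a range of genera; see Remark \ref{syzygies}.

\subsection{Future work}

Theorem \ref{main} falls short of the central open problem, which is whether the Faber-Zagier relations are all the relations in $R^*(\M_g)$ \cite{PP}. It produces every candidate for a further relation, but does not decide whether any candidate vanishes in the Chow ring. It also gives neither a closed formula for the rank of (\ref{pairing}) nor a bound on the values of $n$ needed to span $U\cap\Lambda_d$.

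\subsection{Outline of the paper}

In Section \ref{prelim}, we express the pairing in terms of integrals between two points where a function takes the same value, and we recover the $\E_n(\sigma)$ from the case of a cubic. In Section \ref{invariants}, we show that the polynomial invariants of the Hopf flows on an interval are generated by moments. In Section \ref{proof}, we prove Theorem \ref{main} by turning each linear functional that kills $U$ into such an invariant.

\section{Preliminaries on the pairing and its periods}\label{prelim}

The integers $g$, $d$, and $k=g-2-d$ are fixed throughout.

\subsection{Kappa series}

For a power series $s(u)=\sum_{j\geq0}s_ju^j$ with $s_0$ invertible, set
\[
K(s)=s_0^{2-2g}\exp\Big(-\sum_{j\geq1}\kappa_j\,[u^j]\log(s/s_0)\Big),
\]
and let $K_j(s)$ be its part of degree $j$ in the kappa classes. Then $K(ss')=K(s)K(s')$. When $s_0=1$, the coefficients in $K_j(s)$ of the monomials $s_I=\prod_{i\in I}s_i$, for $I$ a partition of $j$, form a basis of $\Lambda_j$. Indeed, this is clear for monomials in the coefficients of $\log s$, and the two sets of variables are related by a graded automorphism.

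A linear functional $\phi$ on $\Lambda$ is therefore the same as a sequence of elements
\[
\phi(K_j(s))\in s_0^{2-2g}\,\Q[s_1/s_0,s_2/s_0,\ldots],\qquad j\geq0,
\]
of weight $j$, where $s_i$ has weight $i$. We record it in the series
\[
\Pi_\phi(s,x)=\sum_{j\geq0}\phi(K_j(s))\,x^{j-d-1}.
\]
Let
\[
y_i=y_i(s,x)=\sum_{j\geq0}\frac{s_j\,x^{i+j}}{(2i+2j+1)!!}.
\]
For each partition $I$ of $k$, define a functional $\phi_I$ on $\Lambda$ by
\begin{equation}\label{phiI}
\Pi_{\phi_I}(s,x)=(xy_0^2)^{1-g}\prod_{i\in I}\frac{y_i}{y_0}.
\end{equation}
This has the required form because $k+1-g=-d-1$.

\begin{lemma}\label{kernel}
The kernel of (\ref{pairing}) in $\Lambda_d$ is $\Lambda_d\cap\bigcap_{|I|=k}\ker\phi_I$.
\end{lemma}

\begin{proof}
We use Faber's intersection number formula, proved in \cite{GP, Givental} and in \cite{LX}. It states that, for $j_1,\ldots,j_n\geq0$ with sum $g-2$,
\[
\int_{\Mb_{g,n}}\lambda_g\lambda_{g-1}\prod_{a=1}^n\psi_a^{j_a+1}=c_g\,\frac{(2g-3+n)!}{(2g-3)!\,\prod_a(2j_a+1)!!},
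\]
where $c_g\neq0$ depends only on $g$. For $s_0=1$, the standard conversion between kappa and psi classes \cite{KMZ} reads
\[
K(s)=\sum_{n\geq0}\frac1{n!}\,\pi_{n*}\prod_{a=1}^n\psi_a\big(1-s(\psi_a)\big),
\]
where $\pi_n:\Mb_{g,n}\rightarrow\Mb_g$ is the forgetful map. The binomial theorem now gives
\[
\int_{\Mb_g}K(s)\lambda_g\lambda_{g-1}=c_g\,[x^{g-2}]\,y_0(s,x)^{2-2g}.
\]
Replace $s$ by $ss'$, with $s'_0=1$, and note that $y_0(ss',x)=\sum_is'_iy_i(s,x)$. Let $m_I\in\Lambda_k$ be the coefficient of $s'_I$ in $K_k(s')$. Extracting the coefficient of $s'_I$ shows that the pairing of $K_d(s)$ with $m_I$ is a nonzero constant times
\[
[x^{g-2}]\,y_0^{2-2g}\prod_{i\in I}\frac{y_i}{y_0}=\phi_I(K_d(s)).
\]
The $m_I$ span $\Lambda_k$ and the $K_d(s)$ span $\Lambda_d$, so the lemma follows.
\end{proof}

\subsection{Periods at a critical point}

Let $f(z)$ be a power series with a nondegenerate critical point $c$, and let $\xi$ be a local coordinate with $f=f(c)+\xi^2/2$. The formal Gaussian integral of a form $\eta=\sum_n\eta_n\xi^n\,d\xi$ is
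\[
\langle\eta\rangle=\frac1{\sqrt{2\pi u}}\int e^{-(f-f(c))/u}\,\eta=\sum_{j\geq0}(2j-1)!!\,\eta_{2j}u^j.
\]
We extend it $u$-linearly. It vanishes on all forms $u\,dh-h\,df$.

Suppose that $z_+\neq z_-$ are points near $c$ with $f(z_+)=f(z_-)$. Put
\[
x=2\big(f(z_+)-f(c)\big),
\]
so that $\xi(z_\pm)=\pm\sqrt x$. Integrating term by term with the beta integral gives
\begin{equation}\label{period}
\sqrt x\;y_i(\langle\eta\rangle,x)=\frac1{2\cdot i!}\int_{z_-}^{z_+}\big(f(z_+)-f\big)^i\,\eta.
\end{equation}

We use these formulas over rings of power series in a parameter $w$, with $z_\pm-c$ divisible by $\sqrt w$, so that all substitutions converge. The square roots of $w$ and $f''(c)$ are adjoined when needed and cancel from $\Pi_\phi$.

\subsection{The cubic}\label{cubic}

Let $\zeta$ and $W$ be variables, and set
\[
f=Z^3-3aZ,\qquad a=\zeta^2+\frac W3,\qquad Z_\pm=\zeta\pm\sqrt W.
\]
Then $f(Z_+)=f(Z_-)=2\zeta W-2\zeta^3$. Write $v=W/(3\zeta^2)$. The critical point near $Z_\pm$ is $\tau=\zeta\sqrt{1+v}$, and $f(\tau)=-2\tau^3$. Hence
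\begin{equation}\label{xT}
x=4(\tau^3-\zeta^3+\zeta W)=1728\,\tau^3\,T(v).
\end{equation}

The series $A$ and $B$ are the asymptotic expansions of the Airy function and its derivative; see \cite{BJP}. In our normalization, expanding the Gaussian integral with $f(\tau+y)-f(\tau)=3\tau y^2+y^3$ gives
\[
\langle dZ\rangle=\frac{A(t)}{\sqrt{6\tau}},\qquad\langle Z\,dZ\rangle=-\frac{\tau B(t)}{\sqrt{6\tau}},\qquad t=\frac u{1728\,\tau^3}.
\]

\begin{lemma}\label{expansion}
Let $s=\langle(\alpha(u)+\beta(u)Z)\,dZ\rangle$, where $\alpha=1+\sum_{i\geq1}\alpha_iu^i$ and $\beta=\sum_{i\geq0}\beta_iu^i$. Put $b_{3i}=1728^i\alpha_i$ and $b_{3i+1}=-1728^i\beta_i$. For every functional $\phi$ on $\Lambda$, and for $x$ as in (\ref{xT}),
\[
\Pi_\phi(s,x)=\frac{6^{g-1}}{1728^{d+1}}\sum_\sigma\mathbf b^\sigma\sum_{n\geq0}\phi(\E_n(\sigma))\;\zeta^{k+|\sigma|-2n}\left(\frac W3\right)^{n-d-1}.
\]
\end{lemma}

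\begin{proof}
We have $s=(6\tau)^{-1/2}\Psi(t,\p)$ with $p_i=b_i\tau^i$. Therefore
\[
K_j(s)=(6\tau)^{g-1}(1728\,\tau^3)^{-j}\sum_\sigma\FZ_j(\sigma)\,\mathbf b^\sigma\tau^{|\sigma|}.
\]
Multiply by $x^{j-d-1}$ and sum over $j$. By (\ref{xT}), the coefficient of $\mathbf b^\sigma$ is
\[
\frac{6^{g-1}}{1728^{d+1}}\;\tau^{g-4-3d+|\sigma|}\sum_j\FZ_j(\sigma)\,T(v)^{j-d-1}.
\]
Substitute $\tau=\zeta\sqrt{1+v}$ and expand in $v=W/(3\zeta^2)$.
\end{proof}

Thus $\phi$ kills $U$ exactly when this expansion has no negative powers of $\zeta$.

\section{Invariants of the Hopf flows}\label{invariants}

Let $J=(z^2-1)\Q[z]$. A {\it form of degree $m$} on $J$ is a function $\Theta(f)=\theta(f^{\otimes m})$, where $\theta$ is a symmetric linear functional on $J^{\otimes m}$, called the polarization of $\Theta$. No continuity is assumed. For $l\geq2$, the polynomial $(f^l)'$ lies in $J$, and we set
\[
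(\delta_l\Theta)(f)=\frac d{d\epsilon}\Big|_{\epsilon=0}\Theta\big(f+\epsilon(f^l)'\big).
\]
These vector fields are the flows of the Hopf hierarchy. They preserve the moments
\[
M_i(f)=\int_{-1}^1f^i\,dz,\qquad i\geq1.
\]

\begin{proposition}\label{hopf}
Let $\Theta$ be a form of degree $k$ on $J$ with $\delta_l\Theta=0$ for all $l\geq2$. Then $\Theta$ is a linear combination of the products $\prod_{i\in I}M_i$ with $|I|=k$.
\end{proposition}

A linear relative of this question, for a fixed $f$, is the polynomial moment problem \cite{PM}; we do not use its solution. Our proof filters $\Theta$ by the number of points on which it depends. This is an algebraic version of the diagonal filtration of Gelfand and Fuks \cite{Fuks}.

\subsection{Differential polynomials}

Let $\A=\bigoplus_{\mu\geq1}\A_\mu$ be the space of polynomials in $f,f',f'',\ldots$ without constant term, graded by degree. Let $\partial$ be the total derivative. Let $\B$ be the polynomial ring in the $f^{(i)}(1)$ and $f^{(i)}(-1)$ for $i\geq1$. The $\delta_l$ act as derivations on $\A$ and $\B$, and they commute with $\partial$. Note that
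\begin{equation}\label{el}
\delta_l(f^\mu)=e_l(\mu)\,\partial(f^{\mu+l-1}),\qquad e_l(\mu)=\frac{\mu l}{\mu+l-1}.
\end{equation}

\begin{lemma}\label{local}
\begin{enumerate}
\item[(a)] The kernel of $\delta_2$ on $\B$ consists of the constants.
\item[(b)] Let $V$ be a $\Q[\partial]$-module, let $l\geq2$, and let $\nu\in V\otimes_{\Q[\partial]}\A_\mu$. If $\delta_l\nu\in V\otimes f^{\mu+l-1}$, then $\nu=m\otimes f^\mu$ for a unique $m\in V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the derivation $X=\delta_l-lf^{l-1}\partial$ of $\Q[f,f',\ldots]$, and put $h=l(l-1)f^{l-2}f'$. Then $Xf=0$, $Xf'=hf'$, and
\[
Xf^{(i)}=(i+1)hf^{(i)}+\big(\text{a polynomial in }f,\ldots,f^{(i-1)}\big)\qquad(i\geq2).
\]
Order monomials lexicographically, with higher derivatives first. If $P\notin\Q[f]$, the leading term of $XP$ is a positive multiple of $h$ times the leading term of $P$. Hence $\ker X=\Q[f]$.

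(a) On the derivatives at either endpoint, $\delta_2$ acts as $X$ does for $l=2$. Write $\delta_2=\delta^++\delta^-$ according to the endpoints, and suppose $\delta_2b=0$. The part of $b$ of highest degree in the derivatives at $1$ is killed by $\delta^+$, so that degree is zero. Then $\delta^-b=0$, so $b$ is constant.

(b) Grade $\A_\mu$ by the number of derivatives. It is torsion-free over $\Q[\partial]$, hence free, and $f^\mu$ belongs to a homogeneous basis. Set $\A'_\mu=\A_\mu/\Q[\partial]f^\mu$. It suffices to show that $\delta_l:\A'_\mu\rightarrow\A'_{\mu+l-1}$ is split injective. For graded free modules, this follows from injectivity modulo $\partial$.

So let $P\in\A_\mu$ be homogeneous with a positive number of derivatives, and suppose that $\delta_lP\in\partial\A$. Let $P^*$ be the variational derivative of $P$. We use two standard facts \cite{Olver}: the variational derivative on $\A$ has kernel $\partial\A$, and the linearization of $P^*$ is self-adjoint. The hypothesis says that $P^*\cdot(f^l)'\in\partial\A$. Taking the variational derivative gives
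\[
\delta_lP^*-lf^{l-1}\partial P^*=0.
\]
Thus $P^*\in\Q[f]$. Counting derivatives shows that $P^*=0$, so $P\in\partial\A$.
\end{proof}

\subsection{Functionals modulo the diagonals}

Let $\D_r$ be the full linear dual of $\Q[t_1,\ldots,t_r]$. It is a module over $\Q[\partial_1,\ldots,\partial_r]$ by precomposition. Put
\[
\Delta=\prod_{a<b}(t_a-t_b)\prod_a(t_a^2-1),
\]
and let $\overline\D_r$ be the quotient of $\D_r$ by the functionals that kill some power of the ideal $(\Delta)$. The complement of $\{\Delta=0\}$ in $\mathbb R^r$ has $r!$ bounded chambers. They are the permutations of the {\it standard chamber} $-1<t_1<\cdots<t_r<1$.

\begin{lemma}\label{chambers}
The integrals over the bounded chambers form a basis of the common kernel of $\partial_1,\ldots,\partial_r$ on $\overline\D_r$.
\end{lemma}

\begin{proof}
Let $Y$ be a finite union of rational affine subspaces of $\mathbb A^r$, with ideal $I_Y$. Let $C_p(Y)$ be the space of functionals on polynomial $p$-forms that kill $I_Y^N\Omega^p$ for some $N$. The transpose of the exterior derivative makes $C_\bullet(Y)$ a complex. We have
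\[
C(Y\cap Y')=C(Y)\cap C(Y'),\qquad C(Y\cup Y')=C(Y)+C(Y').
\]
The second equality holds because, by the Artin-Rees lemma, $I_Y^M\cap I_{Y'}^M\subset(I_YI_{Y'})^N$ for $M\gg N$.

If $Y$ is a single nonempty subspace, scaling about one of its points gives a homotopy that preserves $I_Y^N\Omega^\bullet$. So the homology of $C(Y)$ is $\Q$, in degree zero. By Mayer-Vietoris and induction on the number of subspaces, integration over rational affine simplices identifies $H_*(Y(\mathbb R);\Q)$ with $H_*(C(Y))$ for every $Y$.

Take $Y=\{\Delta=0\}$. The kernel in question is the top homology of $C(\mathbb A^r)/C(Y)$. It is therefore $H_r(\mathbb R^r,Y(\mathbb R);\Q)$, which has the bounded chambers as a basis.
\end{proof}

Now set
\[
\N_r=\big(\D_r\otimes_{\Q[\partial_1,\ldots,\partial_r]}\A^{\otimes r}\big)\otimes\B,
\]
and define $\overline\N_r$ in the same way from $\overline\D_r$. An element $\ell\otimes P_1\otimes\cdots\otimes P_r\otimes b$ represents the function
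\[
f\mapsto b(f)\cdot\ell\big(P_1(f)(t_1)\cdots P_r(f)(t_r)\big)
\]
on $J$. This is compatible with the $\delta_l$, and the function is unchanged by the action of the symmetric group $S_r$ on $\N_r$.

Let $F_r$ be the span of the functions represented by $\N_0,\ldots,\N_r$, and let $F_{-1}=0$. Every form of degree $k$ lies in $F_k$, since its polarization extends from $J^{\otimes k}$ to $\Q[t_1,\ldots,t_k]$.

\begin{lemma}\label{symbol}
An $S_r$-invariant element $\nu\in\N_r$ represents a function in $F_{r-1}$ if and only if its image in $\overline\N_r$ is zero.
\end{lemma}

\begin{proof}
A functional that kills $(\Delta^N)$ is a sum of functionals, each killing the multiples of a power of one linear factor of $\Delta$. Such a functional depends only on finitely many normal derivatives along a hyperplane $t_a=t_b$ or $t_a=\pm1$. This proves the ``if'' direction.

For the converse, we may assume that $\nu$ has degree $m$ in $f$. Regard $J^{\otimes m}$ as an ideal of $\Q[z_1,\ldots,z_m]$, and put $z_\pm=\pm1$. Consider surjections
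\[
\pi:\{1,\ldots,m,+,-\}\rightarrow\{1,\ldots,r,+,-\}
\]
that fix $+$ and $-$. Let $L_\pi\cong\mathbb A^r$ be the affine subspace on which $z_i=z_j$ whenever $\pi(i)=\pi(j)$, and let $I_\pi$ be its ideal. Choose an element $i_a$ in each fiber $\pi^{-1}(a)$, with $i_\pm=\pm$, and write $t_a=z_{i_a}$.

Polarization identifies $\A_\mu$ with the symmetric polynomials in $\mu$ derivative operators, with $\partial$ acting as their sum. These form a direct summand of the ring of all polynomials in the operators, and that ring is free over $\Q[\partial]$ on the monomials omitting one chosen operator. Hence the component of $\nu$ whose degrees match the fibers of $\pi$ corresponds to a unique finite sum
\[
\theta_\pi(\varphi)=\sum_{\mathbf n}\ell_{\mathbf n}\big((\partial_z^{\mathbf n}\varphi)|_{L_\pi}\big),\qquad\ell_{\mathbf n}\in\D_r.
\]
Here $\mathbf n=(n_1,\ldots,n_m)$ satisfies $n_{i_a}=0$ for $1\leq a\leq r$, and $n_i\geq1$ if $\pi(i)=\pm$. It suffices to show that each $\ell_{\mathbf n}$ kills a power of $(\Delta)$.

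With a suitable normalization, the polarization of the function represented by $\nu$ is $\sum_\pi\theta_\pi$. By invariance, $\theta_\pi$ depends only on the partition into fibers. Fix $\pi$, and let $G$ be the product of all $z_i-z_j$ with $\pi(i)\neq\pi(j)$, where $i,j\in\{1,\ldots,m,+,-\}$. Any other partition with at most $r+2$ blocks joins two indices that $\pi$ separates, so $G$ vanishes on its subspace. If $\nu$ represents an element of $F_{r-1}$, it follows that $\theta_\pi$ kills $G^NJ^{\otimes m}$ for large $N$.

Let $H$ be the product of the factors $z_i\mp1$ over the $1\leq i\leq m$ with $\pi(i)=\pm$. Then $GH\in J^{\otimes m}$, so $\theta_\pi$ kills the ideal $(G^{N+1}H)+I_\pi^N$ for large $N$. On $L_\pi$, the polynomial $G$ vanishes only where $\Delta$ does. By the Nullstellensatz, $\theta_\pi$ kills the ideal $(\Delta^MH)$ for some $M$. In particular it kills
\[
\Delta^M\varphi(t_1,\ldots,t_r)\prod_{i=1}^m(z_i-t_{\pi(i)})^{n_i}
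\]
for every $\varphi$ and every $\mathbf n$ as above. This gives $\ell_{\mathbf n}(\Delta^M\varphi)=0$.
\end{proof}

By Lemma \ref{symbol}, each function in $F_r$ has a well-defined $S_r$-invariant {\it symbol} in $\overline\N_r$. The symbol vanishes exactly on $F_{r-1}$, and taking symbols commutes with the $\delta_l$.

\subsection{Classification of the invariants}

\begin{proof}[Proof of Proposition \ref{hopf}]
The case $k=0$ is trivial, so let $k\geq1$. Suppose that $\Theta\in F_r$. If $r=0$, then $\Theta=0$ by Lemma \ref{local}(a). If $r\geq1$, we show that $\Theta$ agrees modulo $F_{r-1}$ with a combination of products of moments. Since these products are invariant, the proposition follows by induction on $r$.

Let $\nu\in\overline\N_r$ be the symbol of $\Theta$, so that $\delta_l\nu=0$. The operator $\delta_l$ is a sum of terms $\delta_l^{(a)}$, one for each factor $\A$, and a term acting on $\B$. Each term raises the degree of its own factor by $l-1$. For $l>k+1$, the results lie in different multidegrees, so $\delta_l^{(a)}\nu=0$ for every $a$. By Lemma \ref{local}(b) and (\ref{el}),
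\[
\nu=\sum_\mu m_\mu\otimes f^{\mu_1}\otimes\cdots\otimes f^{\mu_r},
\]
where $m_\mu\in\overline\D_r\otimes\B$ is killed by every $\partial_a$. Such an element is also killed by each $\delta_2^{(a)}$. Hence $\delta_2\nu=0$ and Lemma \ref{local}(a) give $m_\mu\in\overline\D_r$.

Lemma \ref{chambers} now shows that
\[
\Theta=\sum_\mu c_\mu[\mu]+\Theta',\qquad[\mu]=\int_{-1<t_1<\cdots<t_r<1}\;\prod_{a=1}^rf(t_a)^{\mu_a}\,dt_a,
\]
where $\mu$ runs over the compositions of $k$ with $r$ parts, $c_\mu\in\Q$, and $\Theta'\in F_{r-1}$ has degree $k$. It remains to prove that $c_\mu$ is symmetric in the parts of $\mu$, for then
\[
\sum_\mu c_\mu[\mu]=\frac1{r!}\sum_\mu c_\mu\prod_aM_{\mu_a}.
\]

Assume $r\geq2$. By (\ref{el}) and $f(\pm1)=0$,
\[
\delta_l[\mu]=\sum_{a=1}^{r-1}\big(e_l(\mu_a)-e_l(\mu_{a+1})\big)\,[\mu_1,\ldots,\mu_a+\mu_{a+1}+l-1,\ldots,\mu_r].
\]
Fix a composition $\rho$ of $k$ with $r-1$ parts and an index $a$. For $i+j=\rho_a$, let $c_{ij}$ denote $c_\mu$ for the composition $\mu$ obtained by splitting $\rho_a$ into $(i,j)$. For $l>k+1$, take the symbol in $\overline\N_{r-1}$ of the equation
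\[
\sum_\mu c_\mu\,\delta_l[\mu]+\delta_l\Theta'=0.
\]
Extract the component of degree $\rho_a+l-1$ in the $a$th factor, degree $\rho_b$ in the $b$th factor for $b\neq a$, and degree zero in $\B$.

The first sum contributes a combination of chamber integrals tensored with powers of $f$. Its coefficients are fixed linear combinations of the $e_l(i)$ with $1\leq i<\rho_a$. The coefficient of the standard chamber is
\[
\frac1{(r-1)!}\sum_{i+j=\rho_a}(c_{ij}-c_{ji})\,e_l(i).
\]
The term $\delta_l\Theta'$ contributes $\delta_l^{(a)}\nu'$, where $\nu'$ is the component of multidegree $\rho$ in the symbol of $\Theta'$. The two contributions cancel, so Lemma \ref{local}(b) applies to $\nu'$ in the $a$th factor. By (\ref{el}), $\delta_l^{(a)}\nu'$ is then $e_l(\rho_a)f^{\rho_a+l-1}$ tensored with an element independent of $l$.

The rational functions $l\mapsto e_l(i)/l$ have distinct poles, so they are linearly independent on the integers $l>k+1$. The chamber integrals are independent by Lemma \ref{chambers}. Hence $c_{ij}=c_{ji}$, as required.
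\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

We show that the $\phi_I$ form a basis of the space of functionals on $\Lambda$ that kill $U$.

\subsection{Existence of the limit}

\begin{lemma}\label{hold}
Each $\phi_I$ kills $U$.
\end{lemma}

\begin{proof}
In Lemma \ref{expansion}, treat the $\alpha_i$ and $\beta_i$ as formal variables. The integral of a polynomial in $Z,\zeta,W$ from $\zeta-\sqrt W$ to $\zeta+\sqrt W$ lies in $\sqrt W\,\Q[\zeta,W]$. Moreover, $y_i(u^ls,x)=y_{i+l}(s,x)$. So by (\ref{period}), each $\sqrt{x/W}\,y_i(s,x)$ is affine-linear in these variables, with coefficients in $\Q[\zeta,W]$. For $i=0$, its constant term is $1$.

By (\ref{phiI}), the coefficient of each $\mathbf b^\sigma$ in $\Pi_{\phi_I}(s,x)$ therefore lies in $W^{1-g}\Q[\zeta,W]$. It has no negative powers of $\zeta$, and Lemma \ref{expansion} gives the result.
\end{proof}

\subsection{From the cubic to an arbitrary function}

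Consider
\[
f=(z^2-w)(q_0+q_1z+q_2z^2+\cdots),\qquad z_\pm=\pm\sqrt w,
\]
over $\Q[q_0^{\pm1},q_1,q_2,\ldots][[w]]$. There is a unique critical point $c$ divisible by $w$, and $x=-2f(c)=2q_0w+O(w^2)$. For a functional $\phi$ on $\Lambda$, set
\[
\Theta_\phi=w^{g-1}\,\Pi_\phi(\langle dz\rangle,x)\;\in\Q[q_0^{\pm1},q_1,q_2,\ldots][[w]].
\]

\begin{lemma}\label{theta}
\begin{enumerate}
\item[(a)] Each monomial $w^N\prod_iq_i^{n_i}$ of $\Theta_\phi$ satisfies $\sum n_i=k$ and $\sum(i+2)n_i=2N$.
\item[(b)] For $l\geq2$, the derivative of $\Theta_\phi$ in the direction $(f^l)'$, with $w$ fixed, is zero.
\item[(c)] The map $\phi\mapsto\Theta_\phi$ is injective.
\item[(d)] We have
\[
\Theta_{\phi_I}=\prod_{i\in I}\frac1{2\sqrt w\;i!}\int_{-\sqrt w}^{\sqrt w}(-f)^i\,dz.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $s=\langle dz\rangle$.

(a) Replacing $f$ by $\mu f$ multiplies $K_j(s)$ by $\mu^{g-1-j}$ and $x$ by $\mu$, so it multiplies $\Theta_\phi$ by $\mu^k$. Replacing $f(z)$ by $f(\mu z)$ fixes $x$ and multiplies $K_j(s)$ by $\mu^{2g-2}$, $w$ by $\mu^{-2}$, and $q_i$ by $\mu^{i+2}$. So it fixes $\Theta_\phi$.

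(b) Modulo $\epsilon^2$, we have $f+\epsilon(f^l)'=f(z+\epsilon lf^{l-1})$. The critical value is unchanged, and the function $z(\xi)$ changes by $-\epsilon l(f(c)+\xi^2/2)^{l-1}$. This is even in $\xi$, so $s$ is unchanged.

(c) Let $j$ be the least degree in which $\phi$ is nonzero. The coefficient of $w^{k+j}$ in $\Theta_\phi$ is $(2q_0)^{j-d-1}\phi(K_j(s))$, evaluated at $w=0$. It is nonzero, because at $w=0$ the function $z(\xi)$, and hence $s$, can be prescribed arbitrarily.

(d) This follows from (\ref{phiI}) and (\ref{period}), since $xy_0^2=w$.
\end{proof}

\begin{lemma}\label{regular}
If $\phi$ kills $U$, then $\Theta_\phi$ contains no negative powers of $q_0$.
\end{lemma}

\begin{proof}
By Lemma \ref{theta}(a), we may set $q_1=1$. Let
\[
S=\Q[q_2,q_3,\ldots][[q_0,w]]\quad\subset\quad S'=\Q[q_2,q_3,\ldots]((q_0))[[w]],
\]
and let $\mathfrak m=(q_0,w)\subset S$. We must show that $\Theta_\phi\in S$.

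We use the formal version of the cubic normal form of Chester-Friedman-Ursell \cite{CFU}. There are $a,b\in\mathfrak m$ and $Z\in S[[z]]$ such that
\[
f=Z^3-3aZ+b,\qquad Z\equiv z(1+q_2z+q_3z^2+\cdots)^{1/3}\mod\mathfrak m.
\]
They are constructed order by order in $\mathfrak m$: an error term is a linear function of $Z$ plus a multiple of $3Z^2$, and it is absorbed by changing $a$, $b$, and $Z$.

Write $Z(\pm\sqrt w)=\zeta\pm\sqrt W$. Then $\zeta\in\mathfrak m$, and $W$ is $w$ times a unit of $S$. The equation $f(\sqrt w)=f(-\sqrt w)$ gives $a=\zeta^2+W/3$. Modulo $w$, the point $z=0$ is critical, and comparing second derivatives there gives $2q_0\equiv6\zeta Z'(0)^2$. Consequently
\[
S=\Q[q_2,q_3,\ldots][[\zeta,W]],\qquad S'=\Q[q_2,q_3,\ldots]((\zeta))[[W]].
\]
Also $Z(c)^2=a$ and $Z(c)\equiv\zeta$ modulo $w$, so $Z(c)=\tau$. We are thus in the situation of Section \ref{cubic}, with the form $dz=h(Z)\,dZ$ for some $h\in S[[Z]]$ satisfying $h(0)\equiv1$ modulo $\mathfrak m$.

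Repeated Weierstrass division by $df/dZ=3(Z^2-a)$ shows that, modulo forms $u\,d\tilde h-\tilde h\,df$ with $\tilde h\in S[[Z,u]]$,
\[
h(Z)\,dZ\equiv\gamma\cdot\big(\alpha(u)+\beta(u)Z\big)\,dZ.
\]
Here $\gamma$ is a unit of $S$, $\alpha,\beta\in S[[u]]$, and $\alpha(0)=1$. By Lemma \ref{expansion}, $\Theta_\phi$ is a unit of $S$ times
\[
\sum_\sigma\mathbf b^\sigma\sum_{n\geq0}\phi(\E_n(\sigma))\;\zeta^{k+|\sigma|-2n}\left(\frac W3\right)^{n+k},
\]
with every $b_i\in S$. Modulo any power of $W$, this sum converges $\zeta$-adically. Since $\phi$ kills $U$, each term lies in $S$, and so does the sum.
\end{proof}

\subsection{Completeness of the relations}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\phi$ be a functional on $\Lambda$ that kills $U$. By Lemmas \ref{regular} and \ref{theta}(a), only finitely many monomials of $\Theta_\phi$ survive when all but finitely many $q_i$ are set to zero. We may therefore put $w=1$ and obtain a form of degree $k$ on $J$. This form determines $\Theta_\phi$, again by Lemma \ref{theta}(a). By Lemma \ref{theta}(b), it is killed by every $\delta_l$.

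Proposition \ref{hopf} and Lemma \ref{theta}(d) show that $\Theta_\phi$ is a linear combination of the $\Theta_{\phi_I}$. By Lemma \ref{theta}(c), $\phi$ is the same combination of the $\phi_I$. Together with Lemma \ref{hold}, this proves that
\[
U=\bigcap_{|I|=k}\ker\phi_I.
\]
Lemma \ref{kernel} now identifies $U\cap\Lambda_d$ with the kernel of the pairing.

The moments $M_i$ are algebraically independent on $J$, since their differentials at any nonzero $f$ are linearly independent. So the $\phi_I$ are linearly independent, which gives the codimension of $U$. Finally, a polynomial that vanishes in $R^d(\M_g)$ lies in the kernel of (\ref{pairing}), and hence in $U$.
\end{proof}

\begin{remark}\label{FZinside}
The Faber-Zagier relations can be seen in $U$ directly. Suppose that $g-1+|\sigma|-3d=-2m$ with $m\geq1$. We have
\[
T'(v)=\frac{3-v}{288\,(1+v)^{5/2}},
\]
and $\FZ_d(\sigma)$ is the residue of $\sum_j\FZ_j(\sigma)T^{j-d-1}\,dT$. Computing this residue in the variable $v$ gives
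\[
\FZ_d(\sigma)=\frac1{288}\sum_{n=\max(0,d-m)}^{d}\E_n(\sigma)\cdot[v^{d-n}]\,(3-v)(1+v)^{m-1}.
\]
Every term lies in $U$, because $2(d-m)=k+|\sigma|+1$. This recovers the known fact that these relations hold in the Gorenstein quotient.
\end{remark}

\begin{remark}\label{syzygies}
The part of $\E_n(\sigma)$ of degree $n$ is $96^{d+1-n}\FZ_n(\sigma)$. Changing the genus only multiplies the Faber-Zagier series by a power of $1-p_1$. So the span of the $\FZ_n(\sigma)$ with $|\sigma|<2n-k$ does not depend on $\kappa_0$. It is the sum of the spaces of Faber-Zagier relations of degree $n$ in genera $n+k$ and $n+k+1$, which supply the two parities of $|\sigma|$.

A linear dependence among these relations gives a combination of the $\E_n(\sigma)$ of degree less than $n$. One may then cancel its top-degree part against other elements of $U$, and continue. Theorem \ref{main} says that every homogeneous polynomial of degree $d$ reached in this way lies in the kernel of the pairing in genus $g$, and that every element of the kernel is reached.
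\end{remark}

\end{document}
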